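\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=22mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mthm}{Main Theorem}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\VV}{\mathsf{V}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\AAA}{\mathsf{A}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\BP}{\mathsf{BP}}
\newcommand{\Num}{\mathcal{N}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Zhu}{Zhu}
\DeclareMathOperator{\Wak}{Wak}

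\begin{document}

\title[Relaxed highest-weight modules at all noncritical levels]{Classifying relaxed highest-weight modules for Bershadsky--Polyakov algebras and type-$A$ W-algebras at all noncritical levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fehily, Kawasetsu and Ridout classified the simple relaxed highest-weight modules of the simple Bershadsky--Polyakov algebras at admissible nonintegral levels. We remove the restrictions on the level, the rank and the nilpotent: the simple lower-bounded Ramond modules are classified for every simple W-algebra of type $A$ at every noncritical level. There are two main steps. First, the annihilator in $\mathsf{V}^k(\mathfrak{sl}_n)$ of a simple highest-weight module depends only on its affine Robinson--Schensted shape. Second, for every simple Lie algebra and every nilpotent, the reduction of a noncritical simple affine vertex algebra is zero or simple, as conjectured by Kac, Roan and Wakimoto.
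\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The Bershadsky--Polyakov algebra $\BP^k$, $k\ne-3$, is the minimal quantum hamiltonian reduction of $\VV^k(\sll_3)$. It differs from its simple quotient $\BP_k$ exactly when $k+3=\uu/\vv$ for coprime integers $\uu\ge2$ and $\vv\ge1$ \cite{GK}. Fehily, Kawasetsu and Ridout \cite{FKR} classified the simple relaxed highest-weight $\BP_k$-modules for $\uu\ge3$ and $\vv\ge2$. Adamovi\'c and Kontrec \cite{AK} then treated $\vv=1$. For the nonadmissible levels with $\uu=2$, Adamovi\'c, Kawasetsu and Ridout \cite{AKR} reduced the problem to one about the simple $W_3$-algebra. They solved it for $\vv=3$ and left $\vv>3$ open.

The strategy of \cite{FKR} needs two inputs, and neither is available in general. The first is the list of highest-weight modules of the simple affine vertex algebra $\LL_k(\g)$. Arakawa \cite{A16} found this list at admissible levels. At other levels there are individual cases, such as \cite{APV}, and conjectures. These include an explicit conjecture of Jiang and Song \cite{JS} for $\sll_3$ and a conjectural description by Kazhdan--Lusztig cells due to Shan, Yan and Zhao \cite{SYZ}. Generators for the maximal ideal of $\VV^k(\g)$ were recently determined \cite{Jin,JSW}, as were the quasi-lisse levels \cite{ADS}, but the list of modules does not follow directly from these results.

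The second input is that the reduction of $\LL_k(\g)$, if nonzero, is the simple W-algebra. This is a conjecture of \cite{KRW,KW08}. It is known for minimal nilpotents \cite{A05} and in various further cases \cite{A07,A11,AvE}. When the reduction vanishes, a substitute is needed. Here, we supply the first input in type $A$ and the second, with its substitute, in every type.

\subsection{Results}

Put $\kappa=k+h^\vee\ne0$. If $\kappa\in\QQ_{>0}$, write $\kappa=\uu/\vv$ in lowest terms. For $\g=\sll_n$ and $x\in\CC^n$, taken modulo constant vectors, let $L(x)$ be the simple level-$k$ highest-weight module with finite highest weight $x-\rho$. Let $\overline L(x)$ be its top space. Extend $x$ to a sequence by $x_{i+n}=x_i-\kappa$. A \emph{stream} is the set of residues modulo $n$ of integers satisfying
\begin{equation}\label{eq:stream}
i_1<\dots<i_r<i_1+n\vv,\qquad x_{i_1}>\dots>x_{i_r}>x_{i_1}-\uu,\qquad x_{i_s}-x_{i_t}\in\ZZ .
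\end{equation}
The \emph{shape} $\mu(x)$ is the partition of $n$ whose first $p$ parts sum to the largest size of a union of $p$ streams. Its parts are at most $\uu$. Partitions are ordered by dominance.

\begin{mthm}[Theorems \ref{thm:ann} and \ref{thm:order}]\label{m1}
Let $\kappa=\uu/\vv$. There are ideals $\KK_\mu\subset\VV^k(\sll_n)$, indexed by the partitions of $n$ with parts at most $\uu$, such that $L(x)$ has annihilator $\KK_{\mu(x)}$, and $\KK_\mu\subsetneq\KK_\nu$ if $\mu<\nu$. In particular, $L(x)$ is an $\LL_k(\sll_n)$-module if and only if $\mu(x)=(\uu,\dots,\uu,r)$, where $0\le r<\uu$.
\end{mthm}

Let $H$ be the reduction functor of a nilpotent $f$, let $\WW^k(\g,f)=H(\VV^k(\g))$ and let $\WW_k(\g,f)$ be the simple quotient.

\begin{mthm}[Theorem \ref{thm:simple}]\label{m2}
Let $\g$ be any simple Lie algebra, $f$ any nilpotent and $\kappa\ne0$. There is a largest ideal $\II^f$ with $H(\VV^k(\g)/\II^f)\ne0$, and this reduction is $\WW_k(\g,f)$. In particular, $H(\LL_k(\g))$ is zero or simple.
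\end{mthm}

The simple lower-bounded Ramond-twisted $\WW^k(\g,f)$-modules correspond, through their top spaces, to the simple modules $T$ of the finite W-algebra $U(\g,f)$. They include the simple relaxed highest-weight modules. Skryabin's equivalence turns $T$ into a simple $\g$-module $\Sk(T)$, whose annihilator is that of some $\overline L(x)$ by Duflo's theorem. For $f\in\sll_n$ of Jordan type $f_1\ge f_2\ge\cdots$, let $\mu^f$ be the largest partition $\mu$ of $n$ satisfying
\begin{equation}\label{eq:muf}
\mu_1\le\uu\qquad\text{and}\qquad\sum_i\min(\mu_i,j\vv)\ge f_1+\dots+f_j\quad\text{for all }j\ge1 .
\end{equation}

\begin{mthm}[Theorem \ref{thm:W}]\label{m3}
Let $\g=\sll_n$ and $\kappa\ne0$. If $\kappa\notin\QQ_{>0}$, then $\WW_k(\g,f)=\WW^k(\g,f)$. If $\kappa=\uu/\vv$, then $\WW_k(\g,f)=H(\VV^k(\g)/\KK_{\mu^f})$. In this case, a simple $U(\g,f)$-module $T$ with $\Ann\Sk(T)=\Ann\overline L(x)$ is the top space of a Ramond-twisted $\WW_k(\g,f)$-module if and only if $\mu(x)=\mu^f$.
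\end{mthm}

For the Bershadsky--Polyakov algebras, the levels of \cite{FKR} are those with $\mu^f=(3)$. The other nonsimple levels have $\mu^f=(2,1)$. For $y\in\CC^3$ with $y_1+y_2+y_3=0$, set
\begin{equation}\label{eq:param}
j(y)=-y_3-\tfrac12,\qquad \Delta(y)=\frac{4(y_1^2+y_2^2+y_3^2)-2\kappa^2+7\kappa-8}{8\kappa},\qquad \omega(y)=-2y_1y_2y_3 .
\end{equation}
In the notation of \cite{FKR}, let $\mathcal H_y=\mathcal H^{\mathrm{tw}}_{j(y),\Delta(y)}$ and $\mathcal R_{[j],y}=\mathcal R^{\mathrm{tw}}_{[j],\Delta(y),\omega(y)}$. Finally, put
\[
\Xi=\{r-s\kappa : r,s\in\ZZ,\ 1\le r\le\uu-1,\ 0\le s\le\vv-1\}.
\]

\begin{mthm}[Section \ref{sec:bp}]\label{m4}
Let $\uu\ge2$, with $\uu=2$ or $\vv=1$. The simple twisted relaxed highest-weight $\BP_k$-modules are:
\begin{enumerate}
\item[(a)] the $\mathcal H_y$ for which $y_1-y_3\in\Xi$, $y_2-y_3\in\Xi$ or $y_1-y_2\in\Xi\setminus\ZZ$;
\item[(b)] the conjugates of the modules in \textup{(a)};
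\item[(c)] the $\mathcal R_{[j],y}$ for which some difference $y_a-y_b$ lies in $\Xi\setminus\ZZ$, and $j+\frac12+y_c\notin\ZZ$ for $c=1,2,3$.
\end{enumerate}
The simple untwisted ones are the images of those in \textup{(a)} under the spectral flow $\sigma^{-1/2}$.
\end{mthm}

We do not treat the critical level or nonsimple modules, and we do not classify modules outside type $A$.

\subsection{Outline}

Section \ref{sec:ann} proves Main Theorem \ref{m1}. Its model is the Joseph--Vogan theory of primitive ideals; affine annihilators were studied earlier by Frenkel and Malikov \cite{FM}. The idea of taking the Zariski closure of an infinite orbit of modules comes from \cite{AK}, and parabolic Wakimoto modules also appear in \cite{ADS}. Section \ref{sec:W} deduces Main Theorem \ref{m3}, using Zhu algebras as in \cite{A15b,AvE}. Section \ref{sec:bp} specialises to $\BP_k$ and Section \ref{sec:ex} gives examples. The proof of Main Theorem \ref{m2} is independent of the rest and is deferred to Appendix \ref{app}.

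\section{Annihilators of highest-weight modules}\label{sec:ann}

In this section, $\g=\sll_n$, $\VV=\VV^k(\g)$ and $\kappa=\uu/\vv$. We write $\Ann(x)$ for the ideal of those $a\in\VV$ whose fields vanish on $L(x)$.

\subsection{Shapes}

Positive real roots correspond to pairs $i<j$, incongruent modulo $n$ and taken up to a common shift by $n$. The $\widehat\rho$-shifted highest weight takes the value $x_i-x_j$ on the coroot. An affine permutation, meaning a bijection $\pi$ of $\ZZ$ with $\pi(i+n)=\pi(i)+n$, acts by $(\pi x)_i=x_{\pi^{-1}(i)}$. These permutations are generated by the adjacent swaps $s_i$ and the rotation $i\mapsto i+1$.

Call residues $a,b\in\ZZ/n\ZZ$ \emph{linked} if $x_a-x_b\in\ZZ+\kappa\ZZ=\frac1\vv\ZZ$. The resulting equivalence classes will simply be called \emph{classes}. Write $a\prec b$ if there are representatives $i<j$ of $a$ and $b$ with $x_j-x_i\in\ZZ_{\ge0}$. This is a partial order, and the streams are its antichains that lie in one class.

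By the Greene--Kleitman theorem \cite{Gr}, each class determines a partition. Its first $p$ rows count the largest union of $p$ antichains and its first $p$ columns count the largest union of $p$ chains. The shape $\mu(x)$ is the union of these partitions.

The integral Weyl group $W(x)$ is a product of affine symmetric groups, one for each class. The factor for the class of $a$ permutes the positions $i$ with $x_i-x_a\in\ZZ$. Write $x=w\lambda$, with $\lambda$ dominant and $w\in W(x)$ as long as possible. For two such positions $i<j$, we have $x_i\le x_j$ if and only if $w^{-1}(i)>w^{-1}(j)$. Thus $\prec$ is the inversion order of $w^{-1}$. We use three facts about Kazhdan--Lusztig cells in an affine symmetric group.
\begin{enumerate}
\item[(C1)] The two-sided cells are the fibres of the Greene--Kleitman partition of the inversion order \cite{Lu85,Shi}.
\item[(C2)] Elements of one two-sided cell that are comparable in the left preorder lie in one left cell \cite{Lu87}.
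\item[(C3)] Every left cell other than $\{1\}$ is infinite. This is read off from the description of left cells by the affine Robinson--Schensted correspondence \cite{Shi,CPY}.
\end{enumerate}

\subsection{Twisting and cells}

Let $\Num(x)$ be the character of $L(x)$ multiplied by the Weyl--Kac denominator. We suppress multiples of the imaginary root, which are fixed by the Casimir operator. For $z\in W(x)$, define
\[
\Num_z=\sum_{y\ge z}(-1)^{\ell(y)-\ell(z)}Q_{z,y}(1)\,e^{y\lambda},
\]
where the $Q_{z,y}$ are the inverse Kazhdan--Lusztig polynomials of $W(x)$. Kashiwara and Tanisaki \cite{KT} proved that $\Num_z=\Num(z\lambda)$ if $z$ is longest in its coset for the stabiliser of $\lambda$. Otherwise, the sum cancels. Dualising the multiplication rule for the Kazhdan--Lusztig basis gives, for $s$ simple in $W(x)$,
\begin{equation}\label{eq:KL}
s\,\Num_w=\Num_w+\sum_{z\,:\,sz>z}m(w,z)\,\Num_z\qquad\text{if }sw<w .
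\end{equation}
Here, $m$ is the symmetrised Kazhdan--Lusztig $\mu$-function.

\begin{lemma}\label{lem:twist}\leavevmode
\begin{enumerate}
\item[(a)] An ideal $\II$ lies in $\Ann(x)$ if and only if its Zhu image $\Zhu(\II)\subset U(\g)$ annihilates $\overline L(x)$. This is a Zariski-closed condition on $x$.
\item[(b)] $\Ann(x)$ is unchanged by rotating $x$.
\item[(c)] If $x_i-x_{i+1}\notin\ZZ_{>0}$ and $\Num(y)$ appears in the expansion of $s_i\Num(x)$, then $\Ann(x)\subseteq\Ann(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Zhu's theorem. The condition is the vanishing of the Harish-Chandra projection of the weight-zero part of $\Zhu(\II)$.

Rotation acts on modules by an inner automorphism and a spectral flow. The latter replaces $Y(a,z)$ by $Y(\Delta(z)a,z)$, where Li's invertible operator $\Delta(z)$ is built from current modes \cite{Li97}. Both preserve every ideal, which gives (b).

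For (c), we may take $i=1$. We use the twisting functor of Arkhipov, see \cite{AS}. Let $\alpha$ be the first simple root and $F$ the zero mode of $f_\alpha$. It acts injectively on $L=L(x)$, so $L$ embeds in its Ore localisation $L_F$. For $a\in\Ann(x)$,
\[
F^pa_{(m)}=\sum_j\binom pj(F^ja)_{(m)}F^{p-j},
\]
and $F^ja=0$ for large $j$. The right-hand side kills any given vector of $L_F$ once $p$ is large. Hence $\Ann(x)$ annihilates $L_F$.

If $\chi$ is the character of $L/FL$, then $L$ has character $\chi/(1-e^{-\alpha})$ and $L_F/L$ has character $\chi e^{\alpha}/(1-e^{\alpha})$. Twisting $L_F/L$ by an inner lift of $s_1$ therefore gives a module in category $\mathcal O$ with numerator $s_1\Num(x)$. It is annihilated by $\Ann(x)$ and has $L(y)$ as a subquotient.
\end{proof}

Call an affine permutation \emph{neutral} if it keeps every pair $i<j$ with $x_i-x_j\in\ZZ$ in order. A neutral $\pi$ is a product of rotations and of swaps $s_i$ of entries whose difference is not an integer. Such a swap identifies the integral Coxeter systems, so $s_i\Num(x)=\Num(s_ix)$. Applying Lemma \ref{lem:twist} in both directions gives
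\begin{equation}\label{eq:neutral}
\Ann(\pi x)=\Ann(x)\qquad\text{and}\qquad\mu(\pi x)=\mu(x).
\end{equation}

Neutral permutations can \emph{gather} the classes. For a class of size $r$, choose any position $i_1$ in it. Let $i_1<\dots<i_r$ be the first $r$ positions, from $i_1$ on, whose entries lie in $x_{i_1}+\ZZ$. Concatenate these lists in any order and send the result to $1,\dots,n$. This defines a neutral permutation.

\begin{proposition}\label{prop:cells}\leavevmode
\begin{enumerate}
\item[(a)] If $\mu(s_ix)=\mu(x)$, then $\Ann(s_ix)=\Ann(x)$.
\item[(b)] If some class is not a stream, then the factor of $W(x)$ for that class moves $x$ to infinitely many weights with the same shape and annihilator as $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $x=w\lambda$ as above. The right descent set is constant on the left cell of $w$, so every $z$ in this cell is longest in its coset. We claim that $\Ann(w\lambda)\subseteq\Ann(z\lambda)$; equality then follows by symmetry.

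By the definition of left cells, we may assume that $m(w,z)\ne0$, $sw<w$ and $sz>z$, for some simple reflection $s$ of $W(x)$. Gathering conjugates $s$ to some $s_i$, and \eqref{eq:neutral} applies to the whole $W(x)$-orbit. We may thus assume that $s=s_i$. Then, $sw<w$ gives $x_i\le x_{i+1}$, and the claim follows from \eqref{eq:KL} and Lemma \ref{lem:twist}(c).

In (a), only the case $x_i-x_{i+1}\in\ZZ\setminus\{0\}$ remains. There, $s_iw$ is longest in its coset and is comparable with $w$ in the left preorder. The two lie in one left cell, by (C1) and (C2). In (b), the component of $w$ in the given factor is not $1$, so (C1) and (C3) apply.
\end{proof}

\subsection{Identifying the annihilators}

Let $\mu$ be a partition of $n$ with parts at most $\uu$. Compose the parabolic Wakimoto realisation \cite[\S6.3]{Fr}, for the Levi subalgebra with blocks $\mu_1,\mu_2,\dots$, with the projection onto the simple affine factors. The result is a homomorphism
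\[
\VV\longrightarrow\AAA_\mu=\mathsf{G}\otimes\mathsf{H}\otimes\bigotimes_i\LL_{\kappa-\mu_i}(\sll_{\mu_i})
\]
that preserves conformal and $\g$-weights. Here, $\mathsf{H}$ is the nondegenerate Heisenberg algebra of the centre of the Levi subalgebra. The factor $\mathsf{G}$ has one $\beta\gamma$-pair, of conformal weights $1$ and $0$, for each root of the nilradical. We define $\KK_\mu$ to be the kernel. Note that $\AAA_\mu$ is simple.

Cut $1,\dots,n$ into consecutive blocks of sizes $\mu_1,\mu_2,\dots$. Call $x$ \emph{$\mu$-standard} if it decreases along each block by positive integer steps, with total drop less than $\uu$. Each block then gives an admissible weight, hence an $\LL_{\kappa-\mu_i}(\sll_{\mu_i})$-module \cite{A16}. Tensoring these with $\mathsf{G}$ and a Fock module gives an $\AAA_\mu$-module $\Wak(x)$. It has $L(x)$ as a subquotient, so
\begin{equation}\label{eq:standard}
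\KK_\mu\subseteq\Ann(x)\qquad\text{for $\mu$-standard }x .
\end{equation}

By the character formula of \cite{KW88}, the numerator of $\Wak(x)$ is $\sum_w(-1)^{\ell(w)}e^{wx}$, summed over the product of the integral Weyl groups of the blocks. If no two blocks are linked, then this product is $W(x)$ and $x$ is regular and dominant. The numerator is then $\Num(x)$, whence $\Wak(x)\cong L(x)$. A simple vertex algebra acts faithfully on its nonzero modules, so \eqref{eq:standard} is an equality in this case.

\begin{theorem}\label{thm:ann}
For every $x$, we have $\Ann(x)=\KK_{\mu(x)}$.
\end{theorem}
\begin{proof}
Put $\mu=\mu(x)$. If every class is a stream, then gathering makes $x$ $\mu$-standard with unlinked blocks and we are done. This covers the case of $n$ classes. We proceed by downward induction on the number of classes.

Suppose that some class is not a stream. Consider the infinitely many weights of Proposition \ref{prop:cells}(b). Their entries in this class, taken at positions in $[1,n]$, lie in one coset of $\frac1\vv\ZZ$ and have a fixed sum. Their differences are therefore unbounded. Replacing $x$ by one of these weights, we may split the class into nonempty sets $A,B\subset[1,n]$ with
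\[
x_a-x_b>\uu\qquad\text{for all }a\in A,\ b\in B .
\]
Choosing $1\le s\le\vv$ with $x_{a+ns}-x_b\in\ZZ$ shows that $b\prec a$. Thus, no stream meets both $A$ and $B$.

Let $x(\tau)$ be obtained by adding $\tau$ to the entries in $A$. Then, $x(\kappa)$ is obtained from $x$ by moving these entries $n$ places to the right. This is a composition of rotations and of adjacent swaps, each carrying an entry of $A$ rightwards past an entry not in $A$. Each step preserves the relations $b\prec a$, the order on $A$ and the order on its complement. It therefore preserves the shape, and hence the annihilator by Proposition \ref{prop:cells}(a). Iterating gives
\[
\Ann(x(\tau))=\Ann(x)\qquad\text{for all }\tau\in\kappa\ZZ_{\ge0}.
\]
By Lemma \ref{lem:twist}(a), $\Ann(x)\subseteq\Ann(x(\tau))$ for all $\tau\in\CC$.

For all but countably many $\tau$, the weight $x(\tau)$ has the same streams as $x$ and one more class. By induction, $\Ann(x(\tau))=\KK_\mu$ for these $\tau$. Hence $\Ann(x)\subseteq\KK_\mu$. These $\tau$ are Zariski-dense, so Lemma \ref{lem:twist}(a) also gives $\KK_\mu\subseteq\Ann(x(0))=\Ann(x)$.
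\end{proof}

\subsection{Growth}

It remains to tell the $\KK_\mu$ apart. For a $\ZZ_{\ge0}$-graded space $M$ with finite-dimensional pieces, put
\[
\mathsf g(M)=\limsup_{t\to0^+}\frac{6t}{\pi^2}\log\sum_d\dim M_d\,e^{-td}.
\]
If $\dim M_{\le d}\le P(d)\dim N_{\le(1+\epsilon)d}$ for a polynomial $P$, then $\mathsf g(M)\le(1+\epsilon)\mathsf g(N)$. To see this, use $\dim N_{\le e}\le e^{t'e}\sum_d\dim N_d\,e^{-t'd}$, with $t'$ a fixed multiple of $t$ slightly below $t/(1+\epsilon)$.

\begin{proposition}\label{prop:growth}
We have $\mathsf g(\VV/\KK_\mu)=n^2-1-\frac1{\uu\vv}\sum_i(\mu_i^3-\mu_i)$.
\end{proposition}
\begin{proof}
Let $\AAA^\circ\subseteq\AAA_\mu$ be spanned by the monomials that contain no weight-zero mode of a $\gamma$. Each oscillator field contributes $1$ to $\mathsf g(\AAA^\circ)$. By the asymptotics of admissible characters \cite{KW88,KW08}, the factor $\LL_{\kappa-m}(\sll_m)$ contributes $m^2-1-(m^3-m)/\uu\vv$, and its $\limsup$ is a limit. Thus $\mathsf g(\AAA^\circ)$ is the stated number.

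The $\g$-weights of $\VV_d$ and $\AAA^\circ_d$ are sums of at most $d$ roots, and each weight-zero $\gamma$-mode lowers the height. So at most $2nd$ such modes occur in any monomial in the image of $\VV_d$. This gives $\mathsf g(\VV/\KK_\mu)\le\mathsf g(\AAA^\circ)$.

For the converse, choose $x$ to be $\mu$-standard, with unlinked blocks and all steps equal to $1$. Then, $M=L(x)=\Wak(x)$ contains a graded copy of $\AAA^\circ$. Let $|x\rangle\in M_0$ be the highest-weight vector and let $F_p$ be spanned by the products of at most $p$ current modes acting on it. We claim that $F_p\cap M_e$ lies in the image of the map
\begin{equation}\label{eq:image}
(\VV/\KK_\mu)_{\le p+e}\longrightarrow M_e,\qquad a\longmapsto\text{the $M_e$-component of }Y(a,1)|x\rangle .
\end{equation}

Let $\psi$ be a functional on $M_e$, extended by zero, that kills this image. Suppose inductively that $\psi(F_{r-1})=0$, where $r\le p$. Modes commute modulo $F_{r-1}$, so for $a^1,\dots,a^r\in\g$,
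\[
z_1\cdots z_r\,\psi\bigl({:}a^1(z_1)\cdots a^r(z_r){:}\,|x\rangle\bigr)
=\sum_{\substack{m_i\ge0\\ m_1+\dots+m_r=e}}\psi\bigl(a^1_{-m_1}\cdots a^r_{-m_r}|x\rangle\bigr)\,z_1^{m_1}\cdots z_r^{m_r}.
\]
The Taylor coefficients at $(1,\dots,1)$ of the correlator on the left are the numbers $\psi(Y(a,1)|x\rangle)$, where $a=a^1_{-1-j_1}\cdots a^r_{-1-j_r}\mathbf 1$. They vanish for $j_1+\dots+j_r\le e$. The right-hand side is a polynomial of degree at most $e$, so it is zero. Thus $\psi(F_r)=0$, and the claim follows.

Now, $\AAA^\circ_{\le d}$ lies in the span of the Poincar\'e--Birkhoff--Witt monomials of $M_{\le d}$ with at most $Cd$ factors, where $C$ depends only on $n$. Fix $R\ge1$ and order the modes $a_{-m}$ with $m\le R$ to the left. There are polynomially many possible left parts, and the right part has at most $d/R$ factors. The claim about \eqref{eq:image} therefore gives
\[
\dim\AAA^\circ_{\le d}\le P_R(d)\dim(\VV/\KK_\mu)_{\le d+d/R}
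\]
for a polynomial $P_R$. Let $R\to\infty$.
\end{proof}

\begin{theorem}\label{thm:order}
If $\mu<\nu$ have parts at most $\uu$, then $\KK_\mu\subsetneq\KK_\nu$. The maximal ideal of $\VV$ is $\KK_{(\uu,\dots,\uu,r)}$, where $0\le r<\uu$.
\end{theorem}
\begin{proof}
We may assume that $\nu$ arises from $\mu$ by replacing parts $a\ge b$ with $a+1$ and $b-1$. Choose a $\mu$-standard $x$ whose two corresponding blocks are $(a,\dots,2,1)$ and $(b-1,\dots,1,0)$, in that order, and whose other blocks are generic.

Since $a+1\le\uu$, the class formed by these two blocks is the union of the streams with entries $(a,\dots,1,0)$ and $(b-1,\dots,1)$. Its entries take only $a+1$ values modulo $\uu$, so it has no longer stream. Hence $\mu(x)=\nu$, and \eqref{eq:standard} gives $\KK_\mu\subseteq\KK_\nu$. The inclusion is strict by Proposition \ref{prop:growth}, because $\sum_i\mu_i^3<\sum_i\nu_i^3$.

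The maximal ideal is the annihilator of $\LL_k(\g)=L(n-1,\dots,1,0)$. Any $\uu$ or fewer consecutive positions in $[1,n]$ form a stream for this weight, so its shape is $(\uu,\dots,\uu,r)$.
\end{proof}

As $(\uu,\dots,\uu,r)$ is the largest partition with parts at most $\uu$, Main Theorem \ref{m1} follows.

\section{Modules of the simple type-$A$ W-algebras}\label{sec:W}

\subsection{The simple quotient}

We use the reduction functor $H$ of \cite{KRW}, with the Dynkin grading. A prime denotes the contragredient dual.

\begin{theorem}\label{thm:simple}
Let $\g$ be simple, $f$ nilpotent and $\kappa\ne0$. Then:
\begin{enumerate}
\item[(a)] $H(\VV^k(\g)')\cong\WW^k(\g,f)'$.
\item[(b)] There is a largest ideal $\II^f$ with $H(\VV^k(\g)/\II^f)\ne0$, and $H(\VV^k(\g)/\II^f)=\WW_k(\g,f)$.
\end{enumerate}
\end{theorem}

The proof is in Appendix \ref{app}. If $\kappa\notin\QQ_{>0}$, then $\VV^k(\g)$ is simple \cite{GK}, so $\WW^k(\g,f)$ is simple too.

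\subsection{The classification}

Return to $\g=\sll_n$ and $\kappa=\uu/\vv$. We need the following known results.
\begin{enumerate}
\item[(Z1)] The Ramond Zhu algebra of $\WW^k(\g,f)$ is $U(\g,f)$ \cite{DK}. That of $H(\VV/\II)$ is the finite reduction of $U(\g)/\Zhu(\II)$ \cite[Thm.~8.1]{A15b}. Its modules are the $U(\g,f)$-modules $T$ for which $\Zhu(\II)$ annihilates $\Sk(T)$ \cite{Gi,Lo10}.
\item[(Z2)] A primitive ideal of $U(\g)$ annihilates some nonzero $\Sk(T)$ if and only if its associated variety contains $f$ \cite{Gi,Lo10}.
\item[(Z3)] The associated variety of $\Ann\overline L(x)$ is the closure of a nilpotent orbit, whose Jordan type $O(x)$ is the transpose of the Robinson--Schensted shape \cite{Jo,BV}. By Greene's theorem, $O(x)_1+\dots+O(x)_j$ is the largest size of a union of $j$ subsets of $[1,n]$, none containing $a<b$ with $x_a-x_b\in\ZZ_{>0}$.
\end{enumerate}

\begin{lemma}\label{lem:orbit}
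For all $x$ and $j$, we have $O(x)_1+\dots+O(x)_j\le\sum_i\min(\mu(x)_i,j\vv)$. For each partition $\mu$ of $n$ with parts at most $\uu$, some $x$ of shape $\mu$ gives equality for all $j$.
\end{lemma}
\begin{proof}
Consider one of the subsets in (Z3). Its intersection with a class splits into at most $\vv$ pieces, according to the value of $x_a$ modulo $\ZZ$. Each piece is a $\prec$-chain. A union of $j$ such subsets thus meets each class in a union of $j\vv$ chains. Its size is at most that of the first $j\vv$ columns of $\mu(x)$, which is the stated bound.

For equality, give the $i$-th block of $x$ the entries
\[
z_i-t+\kappa\lfloor(t-1)\vv/\mu_i\rfloor,\qquad t=1,\dots,\mu_i,
\]
with the $z_i$ generic. Each block is a stream and a class, so $\mu(x)=\mu$. Modulo $\ZZ$, the block splits into $\vv$ decreasing runs, possibly empty, whose lengths differ by at most $1$. By (Z3), it contributes $\min(\mu_i,j\vv)$.
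\end{proof}

The conditions \eqref{eq:muf} are lower bounds on partial sums of the transpose of $\mu$. They hold for $(1^n)$. They are also preserved by joins, because the partial sums of the transpose of a join are the minima of those of the two transposes. So $\mu^f$ exists.

\begin{theorem}\label{thm:W}
We have $\II^f=\KK_{\mu^f}$. A simple $U(\g,f)$-module $T$ with $\Ann\Sk(T)=\Ann\overline L(x)$ is the top space of a Ramond-twisted $\WW_k(\g,f)$-module if and only if $\mu(x)=\mu^f$.
\end{theorem}
\begin{proof}
Let $T$ and $x$ be as stated. By (Z2), (Z3) and Lemma \ref{lem:orbit}, $\mu(x)$ satisfies \eqref{eq:muf}, so $\mu(x)\le\mu^f$. By (Z1), Lemma \ref{lem:twist}(a) and Theorem \ref{thm:ann},
\begin{equation}\label{eq:crit}
T\text{ is a module for the Zhu algebra of }H(\VV/\II)\iff\II\subseteq\KK_{\mu(x)}.
\end{equation}

Lemma \ref{lem:orbit} provides a weight of shape $\mu^f$ whose orbit closure contains $f$. By (Z1) and (Z2), $H(\VV/\KK_{\mu^f})$ has a nonzero Zhu algebra. Hence $\KK_{\mu^f}\subseteq\II^f$.

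Conversely, $f$ has an even good grading \cite{EK}. It differs from the Dynkin grading by an element $\xi$ that centralises the $\sll_2$-triple, and $L_0-\xi_0$ has spectrum in $\ZZ_{\ge0}$ on $\WW_k(\g,f)$. Twisting the vacuum module by $-\xi$ \cite{Li97} thus gives a lower-bounded Ramond-twisted module. The Zhu algebra of $\WW_k(\g,f)=H(\VV/\II^f)$ is therefore nonzero and has a simple module. Applying \eqref{eq:crit} to it gives $\II^f\subseteq\KK_{\mu(x)}\subseteq\KK_{\mu^f}$.

Finally, for $\mu(x)\le\mu^f$, Theorem \ref{thm:order} shows that $\KK_{\mu^f}\subseteq\KK_{\mu(x)}$ if and only if $\mu(x)=\mu^f$.
\end{proof}

\section{Modules of the simple Bershadsky--Polyakov algebras}\label{sec:bp}

Take $n=3$ and $f$ of Jordan type $(2,1)$. We use the conventions of \cite[\S\S2--3]{FKR}. The twisted Zhu algebra $U(\g,f)$ is generated by $J$, $G^\pm$ and $L$, and has central elements $L$ and $\Omega$. Every simple twisted relaxed highest-weight module is a highest-weight module, the conjugate of one, or has a dense top space. The spectral flow $\sigma^{1/2}$ matches the untwisted and twisted simple highest-weight modules.

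Let $\mathfrak h_0$ be the plane $y_1+y_2+y_3=0$ and let $S_2$ exchange $y_1$ and $y_2$. By \eqref{eq:param}, $y\mapsto(j(y),\Delta(y))$ is an isomorphism of varieties $\iota_0\colon\mathfrak h_0/S_2\to\CC^2$. We represent each point of $\mathfrak h_0/S_2$ by a $y$ with $y_1-y_2\notin\ZZ_{>0}$. Its shape is then well defined, by \eqref{eq:neutral}.

\begin{theorem}\label{thm:bp}
Let $\kappa=\uu/\vv$ and $y_1-y_2\notin\ZZ_{>0}$. Then, $\mathcal H_y$ is a $\BP_k$-module if and only if $\mu(y)=\mu^f$.
\end{theorem}
\begin{proof}
Let $X\subseteq\mathfrak h_0/S_2$ be the set of points of shape $\mu^f$. Let $Z\subseteq\CC^2$ be the set of highest weights of the simple twisted highest-weight $\BP_k$-modules. The set $Z$ is Zariski-closed, as in Lemma \ref{lem:twist}(a).

For $y\in X$, let $x=(y_2,y_3,y_1-\kappa)$. This is a rotation of $y$ with $x_0-x_1\notin\ZZ_{>0}$. By \cite{A05}, $H(L(x))$ is a nonzero simple highest-weight module. Substituting the Dynkin labels $x_i-x_{i+1}-1$ into the weight formulae of \cite[\S4]{FKR} gives $\sigma^{1/2}(H(L(x)))=\mathcal H_y$. As $L(x)$ is a $\VV/\KK_{\mu^f}$-module, its reduction is a $\BP_k$-module. Thus $\iota_0(X)\subseteq Z$.

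The highest-weight theory of finite W-algebras gives a second isomorphism of varieties $\iota\colon\mathfrak h_0/S_2\to\CC^2$ \cite{BGK}. Losev \cite[\S5.1]{Lo11} showed that the simple module $T$ with highest weight $\iota(y)$ satisfies $\Ann\Sk(T)=\Ann\overline L(y)$. Depending on conventions, this holds after applying the diagram automorphism to $\overline L(y)$, which does not affect shapes. Theorem \ref{thm:W} now gives $\iota(X)=Z$.

The automorphism $\iota_0\iota^{-1}$ of $\CC^2$ therefore maps $Z$ into itself. Its iterated images of $Z$ form a descending chain of closed sets, which must stabilise. So it maps $Z$ onto itself, and $\iota_0(X)=Z$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{m4}]
Here, $\mu^f=(2,1)$ and the shapes in Theorem \ref{thm:bp} are at most $\mu^f$, by the proof of Theorem \ref{thm:W}. The condition is therefore that a stream of size $2$ exists. By \eqref{eq:stream}, this means that $y_a-y_b\in\Xi$ for some $1\le a<b\le3$.

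The integers in $\Xi$ are positive, and $(r,s)\mapsto(\uu-r,\vv-s)$ shows that $\Xi\setminus\ZZ$ is stable under negation. So the condition is that of (a), which is $S_2$-invariant. Part (b) and the untwisted statement follow because conjugation and spectral flow preserve $\BP_k$-modules.

For (c), the eigenvalue of $\Omega$ on a highest-weight vector of weight $(i,\Delta(y))$ is
\[
\omega(y)+2\prod_{c=1}^3\bigl(i+\tfrac12+y_c\bigr),
\]
by the formula in \cite[\S3.5]{FKR}. The pairs $(\Delta,\omega)$ thus correspond to the points of $\mathfrak h_0/S_3$. Moreover, the dense module is simple exactly when no $j+\frac12+y_c$ is an integer.

In the quotient of $U(\g,f)$ by $L-\Delta$ and $\Omega-\omega$, the products $G^\pm G^\mp$ are cubic polynomials in $J$. Every nonzero ideal of this quotient is graded by $\operatorname{ad}J$, so it contains a nonzero polynomial in $J$. The quotient therefore acts faithfully on each of its infinite-dimensional simple weight modules.

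Order $y$ so that $y_a-y_b\notin\ZZ_{>0}$ for $a<b$. The top space of $\mathcal H_y$ is then infinite-dimensional. So $\mathcal R_{[j],y}$ is a $\BP_k$-module if and only if $\mathcal H_y$ is. By (a), this happens exactly when some difference lies in $\Xi\setminus\ZZ$.
\end{proof}

For $\uu=2$ and $\vv\ge3$, every simple weight module with finite-dimensional weight spaces is a spectral flow of a relaxed highest-weight module \cite{AKR}. Main Theorem \ref{m4} therefore classifies these too.

\section{Examples}\label{sec:ex}

\subsection*{Example: $\BP_k$ with $\vv=1$}
Here, $\Xi=\{1,\dots,k+2\}$. There are no modules with dense top spaces, and $\mathcal H_y$ is a module exactly when its top space has dimension at most $k+2$. This is the result of \cite{AK}.

\subsection*{Example: $\BP_k$ with $\uu=2$}
Now, $\Xi=\{1\}\cup\{\pm\frac1\vv,\pm\frac3\vv,\dots,\pm\frac{\vv-2}\vv\}$. The highest-weight modules form $\frac12(3\vv-1)$ one-parameter families, and those with dense top spaces form $\frac12(\vv-1)$ two-parameter families. For $\vv=3$, these are the four families and the one family found in \cite{AKR}. The first new level is $k=-\frac{13}5$, with seven and two families, respectively.

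\subsection*{Example: $\LL_k(\sll_3)$ with $\uu=2$}
By Main Theorem \ref{m1}, the module with finite highest weight $\lambda_1\omega_1+\lambda_2\omega_2$ is an $\LL_k(\sll_3)$-module if and only if one of $\lambda_1$, $\lambda_2$ and $\lambda_1+\lambda_2+1$ lies in $\{-2s/\vv:0\le s\le\vv-1\}$. These are the three families of lines conjectured in \cite{JS}, where the fractions are printed with denominator $3$ in place of $\vv$.

\appendix
\section{Proof of Theorem \ref{thm:simple}}\label{app}

Let $\g$ be any simple Lie algebra, $G$ its simply connected group, $\VV=\VV^k(\g)$ and $\WW=\WW^k(\g,f)$. We work inside the equivariant W-algebra introduced by Arakawa \cite{A18}, but do not assume any of its properties. The use of a functional killed by $L_1$ follows the theory of invariant forms in \cite{Li94,Ro}.

\subsection{Quantum hamiltonian reduction}

Fix a triple $(e,h,f)$ and grade $\g=\bigoplus_j\g_j$ by $\frac12\operatorname{ad}h$. The BRST complex of a module $M$ is $C(M)=M\otimes\mathsf F^{\mathrm{ch}}\otimes\mathsf F^{\mathrm{ne}}$. The fermionic ghosts are attached to $\g_{>0}$ and the neutral bosonic ghosts $\Phi_\xi$ to $\xi\in\g_{1/2}$. We use the following results.
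\begin{enumerate}
\item[(H1)] If $M$ is a direct limit of graded modules on which $\g[t]$ integrates to $G[[t]]$, then $C(M)$ has cohomology only in degree $0$. So $H$ is exact on such modules \cite{A15a}.
\item[(H2)] $\WW$ is the space of cocycles in the subalgebra of $C(\VV)$ generated by the $\Phi_\xi$ and the ghost-corrected currents $J^\xi$, $\xi\in\g_{\le0}$. We have $\WW_0=\CC\mathbf 1$, $\WW_{1/2}=0$ and $\WW_1\cong\g^\natural$, the centraliser of the triple \cite{KW04}.
\item[(H3)] The Weyl module of highest weight $\nu$ has lowest conformal weight $h_\nu=(\nu,\nu+2\rho)/2\kappa$. The conformal weights of its reduction lie in $h_\nu-\frac12\nu(h)+\frac12\ZZ_{\ge0}$, by (H1) and the character formula of \cite{KRW}.
\end{enumerate}

Suppose that $\kappa\in\QQ_{>0}$, so that $h_\nu-\frac12\nu(h)\to\infty$. Given $\Delta$, (H1) and (H3) provide a $d$ such that any module whose conformal weights all exceed $d$ has a reduction that vanishes in weights at most $\Delta$. Only finitely many composition factors of $\VV$ or $\VV'$ thus contribute to a given weight of the reduction. Reductions of their subquotients can therefore be computed, weight by weight, from composition factors.

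Let $\Gamma\subseteq\operatorname{Aut}\g$ be the reductive group fixing the triple. It acts on $C(\VV)$ and $C(\VV')$, commuting with the differential and with the Virasoro algebra.

Let $\mathfrak t$ be a Cartan subalgebra of $\g^\natural$ and $\mathfrak l$ its centraliser in $\g$. A Chevalley involution that negates a Cartan subalgebra containing $\mathfrak t$ and $h$ sends the triple to a triple in $\mathfrak l$ with neutral element $-h$. By Mal'cev's theorem, an inner automorphism of $\mathfrak l$ sends it back. The composition is an element $\vartheta\in\Gamma$ that acts as $-1$ on $\mathfrak t$ and twists each finite-dimensional $\g$-module into its dual.

\begin{lemma}\label{lem:Q}
The module $Q=H(\VV')$ has the same graded dimension as $\WW$, and $L_1Q_1=0$.
\end{lemma}
\begin{proof}
We claim that $Q_\Delta\cong\WW_\Delta$ as $\Gamma$-modules. If $\kappa\notin\QQ_{>0}$, then $\VV'\cong\VV$ and this is clear. Otherwise, note that $\VV_d$ and $\VV'_d$ are isomorphic $\operatorname{Aut}\g$-modules, because $\g$ is self-dual. Simple equivariant modules are determined by their top spaces. So $\VV$ and $\VV'$ have the same equivariant composition factors, and the claim follows.

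The map $L_1\colon Q_1\to Q_0$ is thus a $\Gamma$-invariant functional on $\g^\natural$. A $\Gamma$-invariant vector of $\g^\natural$ is central, so it lies in $\mathfrak t$ and is negated by $\vartheta$. Hence there are no nonzero invariant vectors or functionals.
\end{proof}

\subsection{Chiral differential operators}

Let $\DD$ be the level-$k$ algebra of chiral differential operators on $G$ \cite{AG,GMS,Zh}. It is $\ZZ_{\ge0}$-graded and has the following properties.
\begin{itemize}
\item It contains the commutative vertex algebra $\mathcal F=\CC[G[[t]]]$, generated by $\CC[G]$ in weight $0$.
\item It contains commuting \emph{left} and \emph{right} currents, of levels $k$ and $-k-2h^\vee$. For either set of currents, $\DD$ is induced from the corresponding regular action of $\g[t]$ on $\mathcal F$. In particular, $[\xi_{(p)},c_{(m)}]=(\xi c)_{(p+m)}$ for $c\in\CC[G]$.
\item The sum of the two Sugawara vectors is a conformal vector that defines the grading.
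\end{itemize}

Take the coinvariants of $\DD$ for the right action of $\g[t^{-1}]$. The result is a left module, isomorphic as a $\g[t]$-module to $\CC[G[[t]]/G]$. It has the character of $\VV$, and its only $t\g[t]$-invariants are the constants. Its contragredient is therefore generated by a vacuum vector, so the coinvariants are $\VV'$.

Let $\EE=H(\DD)$, reducing with respect to the left currents. Its conformal vector is the sum of that of $\WW$ and the right Sugawara vector. By (H1), we have a surjection of $\WW$-modules
\[
\varpi\colon\EE\longrightarrow Q .
\]
It kills the image of the right Sugawara mode $L_1$, because each term of this mode has a nonpositive current mode on its left.

\begin{proposition}\label{prop:ideal}
An ideal $\mathsf N\subseteq\EE$ that contains the image of a nonzero $a\in\WW$ is equal to $\EE$.
\end{proposition}
\begin{proof}
Call a cocycle of $C(\DD)$ \emph{good} if its class lies in $\mathsf N$. Modes of cocycles preserve good cocycles. Let $U=\exp\g_{>0}$ act on the left. A vector $b\in\mathcal F\otimes\mathsf F^{\mathrm{ne}}$ is a cocycle if and only if
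\begin{equation}\label{eq:closed}
(\xi_{(p)}+\Phi_{\xi,(p)})b=0\qquad\text{for all }\xi\in\g_{>0},\ p\ge0,
\end{equation}
where $\Phi_\xi=0$ for $\xi\in\g_{\ge1}$. In particular, a function in $\CC[G]$ is a cocycle exactly when it is $U$-invariant. We first produce a nonzero good function.

\emph{Step 1: removing the currents.} Consider the span of the ordered monomials in the $J^\xi_{(-p)}$, with $\xi\in\g_{\le0}$ and $p\ge1$, acting on $\mathcal F\otimes\mathsf F^{\mathrm{ne}}$. Filter it by the number of currents. The associated graded space is a polynomial ring over $\mathcal F$. By (H2), $a$ is a nonzero good cocycle in this span.

Let $b$ be any such cocycle of positive degree, and let $p$ be maximal such that some $J^\xi_{(-p)}$ occurs in its symbol. For $c\in\CC[G]^U$, the mode $c_{(p-1)}$ lowers the degree by one and acts on this symbol as
\[
-\sum_\xi(\xi c)\,\frac{\partial}{\partial J^\xi_{(-p)}},
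\]
where $\xi$ runs over a basis of $\g_{\le0}$. The quotient of $G$ by $U$ is quasi-affine, so the matrix $(\xi c)_{\xi,c}$ has rank $\dim\g_{\le0}$ over $\CC(G)$. Hence $c_{(p-1)}b\ne0$ for some $c$. Repeating gives a nonzero good cocycle in $\mathcal F\otimes\mathsf F^{\mathrm{ne}}$.

\emph{Step 2: removing the jets.} The right currents are cocycles and their positive modes lower the grading of $\mathcal F$. Their common kernel in $\mathcal F$ is $\CC[G]$. Applying them gives a nonzero good cocycle $b\in\CC[G]\otimes\mathsf F^{\mathrm{ne}}$.

\emph{Step 3: removing the neutral ghosts.} Let $E$ be a simple $\g$-module with regular highest weight and let $j$ be its largest degree. Take $c\in E_{j-1/2}\otimes E^*\subset\CC[G]$. Let $\xi_\alpha$ be a basis of $\g_{1/2}$ and $\Phi^\alpha$ the ghosts dual to the $\Phi_{\xi_\alpha}$. By \eqref{eq:closed},
\[
\widetilde c=c-\sum_\alpha(\xi_\alpha c)\Phi^\alpha
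\]
is a cocycle. If $b\notin\CC[G]$, let $m\ge0$ be maximal such that some $\Phi^\alpha_{(m)}b$ is nonzero. Then,
\[
\widetilde c_{(m)}b=-\sum_\alpha(\xi_\alpha c)\,\Phi^\alpha_{(m)}b
\]
lies in $\CC[G]\otimes\mathsf F^{\mathrm{ne}}$ and has smaller degree in the ghosts.

The map $\g_{1/2}\to\operatorname{Hom}(E_{j-1/2},E_j)$ is injective. Indeed, its kernel is spanned by root vectors, and $e_\alpha f_\alpha$ does not kill the highest-weight vector. So $\widetilde c_{(m)}b\ne0$ for some $c$. Repeating gives a nonzero good function in $\CC[G]^U$.

\emph{Step 4: reaching the vacuum.} Let $c_1,\dots,c_r$ be a basis of the right $G$-module generated by this function. They are good and have no common zero, so $\sum_ic_ic_i^*=1$ for some $c_i^*\in\CC[G]$. Put $T_i=c_{i,(-1)}$ and $T_i^*=c^*_{i,(-1)}$. All modes of functions commute, and
\[
\sum_iT_iT_i^*=1-\sum_i\sum_{m\ne0}c_{i,(-1-m)}\,c^*_{i,(-1+m)} .
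\]
Each term of the last sum contains a mode that lowers the grading of $\DD$, so this sum is locally nilpotent. Thus $\sum_iT_iT_i^*$ is invertible. It is also null-homotopic on the Koszul complex of $T_1,\dots,T_r$ acting on $C(\DD)$. This Koszul complex is therefore exact.

The $T_i$ commute with the BRST differential, so we have a double complex with finitely many Koszul degrees. By (H1), its BRST cohomology is concentrated in degree $0$. The Koszul complex of the $T_i$ acting on $\EE$ is therefore exact as well. In particular, $\EE=\sum_iT_i\EE\subseteq\mathsf N$.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}(a)]
Let $\varepsilon\in Q'$ be the nonzero functional supported on $Q_0$. By Lemma \ref{lem:Q}, $L_{-1}\varepsilon=0$, so $\mathbf 1\mapsto\varepsilon$ defines a homomorphism $\WW\to Q'$. The graded dimensions agree, so it suffices to prove injectivity. The kernel is an ideal of $\WW$ and each $a$ in it satisfies $\varepsilon\circ Y(a,z)=0$ on $Q$. Put $\phi=\varepsilon\circ\varpi$. Then,
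\[
\phi\ne0,\qquad\phi\circ L_1=0\qquad\text{and}\qquad\phi\circ Y(a,z)=0\qquad\text{on }\EE .
\]

Call a functional $\psi$ on $\EE$ \emph{smooth} if, for each $b\in\EE$, we have $\psi\circ b_{(m)}=0$ for $m\ll0$. We claim that $\phi$ is smooth. Note that $L_1$ is locally nilpotent on $\EE$. Indeed, on $C(\DD)$ it lowers the sum of the gradings of $\DD$ and of the ghosts, and this sum is bounded below. For $b$ of conformal weight $\Delta$, the commutator of $L_1$ and $b_{(m)}$ gives
\[
(2\Delta-m-2)\,\phi\circ b_{(m+1)}=-\phi\circ b_{(m)}L_1-\phi\circ(L_1b)_{(m)} .
\]
By induction on the nilpotency order of $b$, the last term vanishes for $m\ll0$. For such $m$, iteration shows that $\phi\circ b_{(m+1)}$ is a multiple of $\phi\circ b_{(m-j)}L_1^{j+1}$, for every $j\ge0$. It thus kills every vector, which proves the claim.

Now let $\psi$ be smooth with $\psi\circ Y(a,z)=0$. By the commutator formula, each $\psi\circ b_{(m)}$ is smooth. Locality gives $(z-w)^p\,\psi\circ Y(b,w)Y(a,z)=0$ for some $p$. The powers of $w$ are bounded above, so the factor $(z-w)^p$ can be cancelled. Hence $\psi\circ b_{(m)}$ also kills $Y(a,z)$.

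Let $\mathsf N$ be the common kernel of $\phi$ and all its compositions with products of modes. This is a proper ideal of $\EE$. We have just shown that it contains $a_{(-1)}\mathbf 1$. By Proposition \ref{prop:ideal}, $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}(b)]
We have $H(\VV/\II)\ne0$ if and only if $H(\II)_0=0$. By (H1), this condition is preserved by sums of ideals, so $\II^f$ exists. It is $\Gamma$-stable. Put $B=\VV/\II^f$. As $H(B)$ is a quotient of $\WW$, it is generated by its weight-zero line. Every nonzero submodule of $\WW'$ contains the weight-zero line of $\WW'$. It therefore suffices to embed $H(B)$ in $\WW'\cong H(\VV')$.

If $\kappa\notin\QQ_{>0}$, then $B=\VV\cong\VV'$ and we are done. So let $\kappa\in\QQ_{>0}$. By maximality, every nonzero submodule $N\subseteq B$ has $H(B/N)=0$, hence $H(N)=H(B)$. Consequently, there is a $d$, independent of $N$, for which $N_{\le d}\ne0$. Choose $N$ with $\dim N_{\le d}$ minimal and generated by $N_{\le d}$. Then, $N$ is simple. It is the only simple submodule, because $\dim H(B)_0=1$.

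Twisting by $\vartheta$ sends each simple subquotient of $\VV$ to its contragredient, and it commutes with $H$. Since $N$ is $\vartheta$-stable, $N'\cong N$. The composition factors of $B/N$ have zero reduction, so those of $(B/N)'$ do too. Exactness now gives
\[
H(B)=H(N)\cong H(N')\cong H(B')\subseteq H(\VV'). \qedhere
\]
\end{proof}

For minimal $f$, the simplicity of $H(N)$ also follows from \cite{A05}. The results of Section \ref{sec:bp} therefore do not depend on Theorem \ref{thm:simple}(a).

\end{document}
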